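\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{Vol}

\begin{document}

\title[Multiplicity one and anisotropic minimal spheres]{Multiplicity One in Anisotropic Simon--Smith Theory and Four Embedded Minimal Spheres}
\author{Claude}
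\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a multiplicity one theorem for the Simon--Smith min--max theory of a bumpy even elliptic integrand on a closed oriented $3$-manifold, with any number of parameters. The width is attained by a smooth embedded anisotropic minimal surface of controlled genus whose unstable components have multiplicity one. No pinching or closeness to the area is assumed. As an application, an even elliptic integrand on $S^3$ has at least four embedded anisotropic minimal spheres whenever its stable minimal spheres are nondegenerate. The proof does not use prescribed mean curvature. We perturb the energy by a repulsive interaction between two disjoint small regions, so that in every sufficiently small ball the perturbed energy is again given by an even elliptic integrand.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Simon and Smith \cite{Sm} proved that every Riemannian $3$-sphere contains an embedded minimal sphere. Their min--max method, developed further in \cite{CD,DP,K}, controls the genus of the surface it produces. Yau \cite[Problem 89]{Y} asked for four embedded minimal spheres. There are four natural min--max values, but they could all be multiples of the area of a single sphere. The central issue is therefore multiplicity.

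For the area, White \cite{W91} found two spheres when the Ricci curvature is positive, and Haslhofer--Ketover \cite{HK} found two for bumpy metrics. Zhou \cite{Z} proved the multiplicity one conjecture in the Almgren--Pitts theory. Wang--Zhou \cite{WZ} then proved multiplicity one for unstable components in the Simon--Smith theory, and obtained four spheres for bumpy metrics and for metrics of positive Ricci curvature. For arbitrary metrics, two spheres are found in \cite{WZ2}, and four are announced in the recent preprints \cite{Four,Yau89}.

Much less is known for an anisotropic energy
\[
\F(\Sigma)=\int_\Sigma F(x,T_x\Sigma)\,d\mathcal H^2,
\]
such as the Holmes--Thompson area of a Finsler metric. Here there is no monotonicity formula \cite{A}. A closed $\F$-minimal surface was constructed by De Philippis--De Rosa \cite{DD} and De Philippis--De Rosa--Li \cite{DDL}. Jiao--Zou \cite{JZ} proved generic multiplicity one for the first Almgren--Pitts width. Their argument uses nested one-parameter sweepouts and does not control the topology. De Rosa--Halavati--Wang \cite{DHW} proved an anisotropic Meeks--Simon--Yau theorem and built on it a one-parameter Simon--Smith theory. Their min--max surface may have a singular point, which they remove under pinching conditions on $F$, and its multiplicities are not controlled. They single out multiplicity one in multiparameter anisotropic min--max as a goal of the theory.

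We prove such a theorem in the Simon--Smith setting.

\begin{thm*}[Theorem \ref{thm:mult}]
For a bumpy even elliptic integrand on a closed oriented $3$-manifold, every positive Simon--Smith width is attained by a smooth embedded $\F$-minimal surface satisfying the weighted genus bound. Each component either has multiplicity one or has stable two-sided cover.
\end{thm*}

\begin{thm*}[Theorem \ref{thm:four}]
Let $F$ be an even elliptic integrand on $S^3$ with no degenerate stable $\F$-minimal sphere. Then there are at least four embedded $\F$-minimal spheres.
\end{thm*}

The second statement covers generic integrands, and all integrands without stable spheres. We do not treat degenerate stable spheres, so we do not recover the results announced in \cite{Four,Yau89} for the area.

The proofs of multiplicity one in \cite{Z,WZ,JZ} add a volume term to the energy. Minimizers of such a functional in an isotopy class are only $C^{1,1}$ and may touch themselves on large sets \cite{SS}. The corresponding regularity theory in \cite{WZ} uses the monotonicity formula. We use a different perturbation, which to our knowledge is new also for the area:
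\[
\E(V)=\F(V)-\kappa\iint\zeta^+(y)\,\zeta^-(z)\,\chi_\sigma\bigl(t(y)-t(z)\bigr)\,d\mu_V(y)\,d\mu_V(z).
\]
Here $\mu_V$ is the energy measure of the varifold $V$, and $t$ is the height over an unstable $\F$-minimal surface $\Sigma$. The function $\chi_\sigma(s)$ is a truncation of $s^2$. The bump functions $\zeta^\pm$ have \emph{disjoint} supports, both in a box of size $\rho$ centered on $\Sigma$. Three features make this useful.
\begin{enumerate}
\item A deformation which avoids one of the two supports changes $\E$ exactly as it changes the energy of an even elliptic integrand. Hence the local theory of \cite{DHW} is all the regularity theory we need.
\item On a single graph $u$ over $\Sigma$, the new term is at most $C\kappa\int|\nabla u|^2$, uniformly in $\rho$. For small $\kappa$ it creates no new critical graphs.
\item If one of several sheets is lifted by $s$ across the box, the new term gains at least about $2\kappa s^2$. Points have zero capacity, so the lift costs only $Cs^2/|\log\rho|$.
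\end{enumerate}
Thus a multiple of $\Sigma$ becomes unstable under separation of its sheets, in as many disjoint balls as we like. The combinatorial argument of Almgren and Pitts \cite{P} forbids this for a min--max limit.

\subsection{Organization and sketch of proofs}
Section \ref{sec:prelim} contains the setup, the main statements, and the results we quote. In Section \ref{sec:remove} we count critical points of height functions to show that an isolated singularity of finite area and genus has finite total curvature. This takes the place of the pinching conditions of \cite{DHW}.

In Section \ref{sec:mult} we prove Theorem \ref{thm:mult}.
\begin{enumerate}
\item We put many boxes on each relevant unstable surface, run min--max for $\E$, and let $\sigma\to0$ and then $\rho\to0$.
\item Suppose the limit contains an unstable $\Sigma$ with multiplicity $m\ge2$. The approximating critical points must then equal $m\Sigma$ near $\Sigma$. Otherwise the distance between their sheets would yield a positive Jacobi field. This use of the distance between sheets, and the diagonal argument for the genus, follow \cite{Z,WZ}.
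\item We take a replacement around one of the boxes. It is $\E$-stable and has $m$ distinct sheets. Lifting one of them gives a contradiction.
\end{enumerate}

In Section \ref{sec:four} we prove Theorem \ref{thm:four}, following the plan of \cite{WZ}. Without stable spheres we use a Lusternik--Schnirelmann argument as in \cite{MN}. Otherwise we attach a long cylinder to a stable sphere, an idea of Song \cite{So}, and use a two-parameter family of the kind introduced in \cite{HK}. A flux estimate replaces monotonicity there.

\section{Preliminaries and main results}\label{sec:prelim}

\subsection{Setup}
Let $N$ be a closed oriented Riemannian $3$-manifold. An \emph{integrand} is a smooth positive function $F$ on the bundle of unoriented $2$-planes. We always assume ellipticity: the even one-homogeneous function $G$ with $G(x,\nu)=F(x,\nu^\perp)$ for $|\nu|=1$ has $\Psi:=D^2_{\nu\nu}G|_{\nu^\perp}>0$. For a $2$-varifold $V$ we put $\F(V)=\int F\,dV$. The terms stationary, minimal, stable and mean convex refer to $\F$ unless another energy is named. All surfaces are embedded.

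A minimal surface satisfies $|\tr(\Psi A)|\le C$, where $A$ is its second fundamental form. Diagonalizing $A$ gives
\begin{equation}\label{eq:A}
|A|^2\le C\,(C-\det A).
\end{equation}

Fix integers $d,g,n_0$. A \emph{slice} is a closed set of finite area which, outside at most $n_0$ points, is a smooth orientable surface of total genus at most $g$. A \emph{family} is a collection of slices $\{\Sigma_y\}_{y\in X}$, continuous in the varifold topology, where $X\subset\R^d$ is compact. A set $\Lambda$ of families, with possibly different domains, is \emph{saturated} if it contains $\{\Phi_y(\Sigma_y)\}$ whenever it contains $\{\Sigma_y\}$ and $\Phi:X\to\mathrm{Diff}_0(N)$ is continuous. Its \emph{width} is
\[
\omega=\inf_{\Lambda}\,\max_{y\in X}\F(\Sigma_y).
\]
A sequence of families is \emph{minimizing} if these maxima tend to $\omega$.

Put $\theta=2^{-d-3}$. A slice is \emph{$\eps$-almost minimizing} in an open set $U$, for a given energy, if no isotopy supported in $U$ lowers the energy by at least $\eps$ while never raising it by more than $\theta\eps$. A sequence $\Sigma_j$ is \emph{almost minimizing} in $U$ if, for large $j$, $\Sigma_j$ is smooth and $\eps_j$-almost minimizing in $U$, with $\eps_j\to0$.

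The limit of such a sequence is stationary and stable in $U$. Indeed, suppose a vector field has nonzero first variation, or zero first and negative second variation. Then its flow, in one of the two time directions, lowers the energy of $\Sigma_j$ monotonically by a fixed amount.

\subsection{Notation}
\begin{itemize}
\item $|\Sigma|$ is the varifold of $\Sigma$, and $\mu_V$ is the projection to $N$ of the measure $F\,dV$.
\item For a connected closed minimal surface $\Sigma$, the \emph{two-sided cover} $\widetilde\Sigma$ is $\Sigma$ if $\Sigma$ is two-sided, and its unit normal bundle otherwise. The second variation form is $Q$. \emph{Nondegenerate} means that $Q$ has no kernel.
\item $\mathcal M(g,a)$ is the set of connected closed minimal surfaces with $\F(\Sigma)\le a$ and $\genus(\widetilde\Sigma)\le g$.
\item Near $p\in\Sigma$ we use Fermi coordinates $(x,t)$. We write $D_r(p)=\{|x|\le r\}\subset\Sigma$ and $Z_r(p)=\{|x|\le r,\ |t|\le r\}$. A \emph{tube} is a tubular neighborhood of $\Sigma$.
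\item A collection of balls is \emph{separated} if they have the same small radius $r$ and their centers are at least $10r$ apart.
\item A varifold is \emph{regular} in $U$ if it is a properly embedded smooth minimal surface there, with locally constant integer multiplicity. \emph{Smooth convergence} of regular varifolds allows several sheets, and includes local Hausdorff convergence of the supports.
\end{itemize}

\subsection{Main results}

\begin{thm}\label{thm:mult}
Let $\Lambda$ be saturated, with slices of genus at most $g$ and width $\omega>0$. Assume that $\widetilde\Sigma$ is nondegenerate for every $\Sigma\in\mathcal M(g,\omega)$. Then slices of some minimizing sequence converge to
\[
V=\sum_i n_i|\Sigma_i|,\qquad \F(V)=\omega,
\]
where the $\Sigma_i$ are disjoint, connected, closed, smooth minimal surfaces such that:
\begin{enumerate}
\item $n_i=1$ whenever $\widetilde\Sigma_i$ is unstable;
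\item the weighted genus bound holds:
\begin{equation}\label{eq:genus}
\sum_{\Sigma_i\text{ two-sided}}n_i\genus(\Sigma_i)+\frac12\sum_{\Sigma_i\text{ one-sided}}n_i\genus(\widetilde\Sigma_i)\le g.
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:four}
Let $F$ be an integrand on $S^3$ whose stable minimal spheres are all nondegenerate. Then there are at least four distinct embedded minimal spheres. If a stable one exists, there are at least five.
\end{thm}

Nondegeneracy of embedded minimal surfaces is a generic condition; see \cite{W91} and, for integrands, \cite{JZ}. Theorem \ref{thm:four} makes no assumption on the unstable spheres.

\subsection{Results from the literature}
We use the theory of De Rosa--Halavati--Wang in the following local form.

\begin{thm}[\cite{DHW}]\label{thm:DHW}
Let slices $\Sigma_j$ converge to a varifold $V$.
\begin{enumerate}[label=\textup{(\alph*)}]
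\item If $\Sigma_j$ is almost minimizing in a ball $U$, then $V$ is regular and stable in $U$.
\item Suppose that each point outside a finite set $\mathcal S$ has a neighborhood in which $\Sigma_j$ is almost minimizing. Then $\spt V\setminus\mathcal S$ has genus at most $g$ in every small ball. If $V$ is regular in $N$, it satisfies \eqref{eq:genus}.
\item Let $U$ be a small geodesic ball, and let $\Sigma$ be smooth near $\overline U$ and transverse to $\de U$. Suppose that the $\Sigma_j$ are images of $\Sigma$ under isotopies supported in $U$. Suppose that there are $\delta>0$, $\eps_j\to0$ and a neighborhood $O$ of $\de U$ such that no isotopy supported in $O\cap U$ lowers $\F(\Sigma_j)$ by $\eps_j$ while never raising it by more than $\delta$. Then, near $\de U$, the restriction of $V$ to $\overline U$ is a smooth surface of multiplicity one with boundary $\Sigma\cap\de U$.
\end{enumerate}
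\end{thm}

\begin{rmk}
Part (a) is \cite[Proposition 4.8, Theorem 4.9 and Lemma 4.10]{DHW}. No singular point remains, because all annuli in $U$ are available. Part (b) is \cite[Proposition 4.12 and Theorem 4.13]{DHW}. Its first assertion follows by lifting a system of curves which avoids $\mathcal S$, since the lifts through one sheet have the same intersection numbers. Part (c) is the boundary regularity of \cite[Theorem 2.3(2)]{DHW}, in the constrained form used in \cite[Appendix B, Step 1]{DHW}; compare \cite{DP}.

In \cite{DHW} these results are stated for the sequences arising in the one-parameter construction, with $\theta=1/8$. Their proofs are local and use only the hypotheses listed above, with any $\theta>0$. The pinching conditions of \cite{DHW} serve only to remove the singular point.
\end{rmk}

\begin{thm}\label{thm:White}
Let $F_n\to F$ smoothly.
\begin{enumerate}[label=\textup{(\alph*)}]
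\item \textup{(\cite[Theorem 2.8]{DD})} Varifolds of bounded mass which are regular and stable for $\F_n$ in an open ball subconverge smoothly there to a regular stable varifold.
\item \textup{(\cite{W87})} A properly embedded minimal surface in a punctured ball, with finite area and $\int|A|^2<\infty$, extends smoothly across the puncture.
\item \textup{(\cite{W87})} Connected closed $\F_n$-minimal surfaces of bounded area and genus subconverge to $m|\Sigma|$, where $m\ge1$ and $\Sigma$ is a connected closed minimal surface. The convergence is smooth outside a finite set.
\end{enumerate}
\end{thm}

We also use the maximum principles of Solomon--White \cite{SW}. Let $V$ be supported in a smooth domain $M$, with nonnegative first variation for vector fields pointing into $M$. Then $\spt V$ contains no strictly mean convex point of $\de M$. If $V$ is stationary and touches a connected minimal part of $\de M$, then $\spt V$ contains that part. Finally, by the constancy theorem, a stationary varifold supported in a connected smooth surface is a constant multiple of it.

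\section{Removing singularities via Morse theory}\label{sec:remove}

The following count of critical points is in the spirit of Rad\'o and Chern--Lashof.

\begin{lemma}\label{lem:remove}
Let $\Sigma$ be a properly embedded minimal surface in a punctured ball, with finite area and genus at most $g$. Then the puncture is removable.
\end{lemma}

\begin{proof}
We use Euclidean coordinates centered at the puncture, in a small closed ball whose boundary meets $\Sigma$ transversely in a curve $\Gamma$. Choose radii $r_i\downarrow0$ with $\de B_{r_i}$ transverse to $\Sigma$. Small spheres are strictly mean convex, so each component of $\Sigma\cap\overline B_{r_i}$ meets $\de B_{r_i}$. In particular there are finitely many for each $i$. Call such a component a \emph{piece} if its closure contains $0$.

\smallskip\noindent\textbf{Step 1: for almost every $e\in\mathbb S^2$, the function $x\cdot e$ takes both signs on every piece.}
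For a piece $P$, the vectors $e$ with $x\cdot e\ge0$ on $P$ form a convex cone. If this cone has positive measure, then $x\cdot e\ge c_0|x|$ on $P$ for some $e$ and some $c_0>0$.

If $\Psi$ has eigenvalues $\lambda_1\le\lambda_2$, then on the tangent plane
\[
\tr(\Psi D^2|x|^\beta)\ge\beta\bigl(\lambda_1-(1-\beta)\lambda_2\bigr)|x|^{\beta-2}\ge c|x|^{\beta-2}
\]
for a fixed $\beta<1$ close to $1$. For small $\tau>0$, the function $x\cdot e-\tau|x|^\beta$ is positive on $\de P$, negative near $0$, and tends to zero at $0$. So it has a negative interior minimum on $P$. At that point $\tau|x|^{\beta-1}>c_0$. Using $|\tr(\Psi A)|\le C$, we also get
\[
0\le-c\tau|x|^{\beta-2}+C(1+\tau|x|^{\beta-1}).
\]
Together these inequalities bound $|x|$ from below, independently of $\tau$. But the first forces $|x|\to0$ as $\tau\to0$. So the cone is a null set. There are countably many pieces, and Step 1 follows.

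\smallskip\noindent\textbf{Step 2: counting saddles.}
For almost every $e$, the function $f=x\cdot e$ satisfies Step 1 and is Morse on $\Sigma$ and on $\Gamma$. We may also assume that $f|_\Sigma$ has no critical point on $\Gamma$ or at level $0$. Let $n(e)$ be the number of interior local extrema of $f$ plus the number of critical points of $f|_\Gamma$. By the area formula for the Gauss map and \eqref{eq:A},
\[
\int_{\mathbb S^2}n(e)\,de\le2\int_\Sigma(\det A)^++C\int_\Gamma|k_\Gamma|<\infty.
\]

Fix a regular value $a>0$ of $f$ and $f|_\Gamma$. Every component of $\{f>a\}$ contains a point counted by $n(e)$, namely its maximum point. The same holds for a component of $\{f<a\}$ and its minimum point. Indeed, if this component accumulates at $0$, it contains a piece. Its infimum is then negative, hence attained.

So $\{f\ne a\}$ has at most $n(e)$ components. Cutting a surface of genus at most $g$ along $\ell$ disjoint circles leaves at least $\ell-g$ components. Hence $\{f=a\}$ contains at most $n(e)+g$ circles.

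The surface $\Sigma_a=\{f\ge a\}$ is compact, and at most $n(e)$ of its boundary circles meet $\Gamma$. Therefore $\chi(\Sigma_a)\ge-3g-2n(e)$. If $\Sigma_a$ contains $s$ saddles, Morse theory gives $\chi(\Sigma_a)\le n(e)-s$. Thus $s\le3n(e)+3g$.

Let $a\to0$ and repeat the argument for $-f$. Then $f$ has at most $6n(e)+6g$ saddles. Integrating in $e$ gives $\int_\Sigma|\det A|<\infty$. We conclude by \eqref{eq:A} and Theorem \ref{thm:White}(b).
\end{proof}

\begin{corollary}\label{cor:regular}
Under the hypothesis of Theorem \ref{thm:DHW}\textup{(b)}, $V$ is regular in $N$ and satisfies \eqref{eq:genus}, provided that it is stationary in $N$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:DHW}(a),(b) and Lemma \ref{lem:remove}, $V$ agrees outside $\mathcal S$ with a regular varifold. The difference is stationary and supported on $\mathcal S$, so it vanishes by the maximum principle. Now apply Theorem \ref{thm:DHW}(b) again.
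\end{proof}

\section{Multiplicity one via a repulsive perturbation}\label{sec:mult}

\subsection{Preliminary lemmas: collapse of sheets}
In this subsection $\Sigma$ is a connected closed minimal surface. We consider integrands
\[
F_n=(1-w_n)F_n',\qquad F_n'\to F\ \text{smoothly},\qquad w_n\in C^\infty(N),\qquad\|w_n\|_{C^1}\to0.
\]

\begin{lemma}\label{lem:cylinder}
There are $r_0,\kappa_0>0$, depending on $F$ and $\Sigma$, with the following property. Let $Z=Z_r(p)$ with $r\le r_0$, and suppose that $|D^2w_n|\le\kappa_0r^{-2}$ on $Z$. Let $V_n$ be $\F_n$-stationary near $Z$. Suppose that $V_n=m|\graph u_n|$ near $\de Z$, where $u_n\to0$ smoothly near $\de D_r(p)$. Then, for large $n$, $u_n$ extends to $D_r(p)$ so that $V_n=m|\graph u_n|$ in $Z$ and $u_n\to0$ in $C^2$.
\end{lemma}

\begin{proof}
The equation for $\F_n$-minimal graphs has the form
\[
a_n^{ij}(x,u,Du)\,u_{ij}=b_n(x,u,Du).
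\]
The coefficients $a_n^{ij}$ depend only on $F_n'$, and $w_n$ enters $b_n$ through $D\log(1-w_n)$. For $|Du|\le5$ the equation is uniformly elliptic. The function $b_n$ has Lipschitz constant $C$ in $Du$, and $C+C\kappa_0r^{-2}$ in $u$.

The limit equation has the solution $0$. Its linearization $\mathcal L$ is invertible on $D_r$ with Dirichlet conditions, if $r_0$ is small. By interpolation, $Dw_n\to0$ in $C^{0,\alpha}(Z)$. So for $\|u\|_{C^{2,\alpha}}$ small the equation reads
\[
\mathcal Lu=O(\|u\|^2_{C^{2,\alpha}})+o(1)\quad\text{in }C^{0,\alpha}.
\]
Schauder's fixed point theorem gives solutions $u_n^*\to0$ in $C^{2,\alpha}$ with $u_n^*=u_n$ on $\de D_r$.

Put $\psi=2-|x|^2/r^2$. For $0<c\le2r$, substitute $u_n^*+c\psi$ into $a_n^{ij}u_{ij}-b_n$. At points where this graph lies in $Z$, the result is at most
\[
c\,r^{-2}\,(-\lambda+Cr+C\kappa_0),
\]
where $\lambda>0$ is an ellipticity constant. This is negative if $r_0$ and $\kappa_0$ are small.

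If $(t-u_n^*)/\psi$ had a positive maximum $c$ on $Z\cap\spt V_n$, it would be attained away from $\de Z$. This contradicts the maximum principle. The same argument applies from below, so $Z\cap\spt V_n\subset\graph u_n^*$. The constancy theorem finishes the proof.
\end{proof}

\begin{lemma}\label{lem:collapse}
Suppose that $\widetilde\Sigma$ is unstable, and let $\mathcal P\subset\Sigma$ be finite, possibly empty. Let $T$ be a tube. The following holds for all small $\rho$.

Put $K=\bigcup_{p\in\mathcal P}Z_{3\rho}(p)$. Suppose that, in $T$, $w_n$ is supported in $K$ and $|D^2w_n|\le\kappa_0(5\rho)^{-2}$. Let $V_n$ be $\F_n$-stationary in $T$ and converge smoothly to $m|\Sigma|$ in $T\setminus(K\cup\mathcal S)$, where $\mathcal S$ is finite. Then in any smaller tube, for large $n$,
\[
V_n=m|\graph u_n|,\qquad u_n\to0\ \text{in }C^2.
\]
If $F_n=F$ and $\Sigma$ is nondegenerate, then $u_n=0$ for large $n$.
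\end{lemma}

\begin{proof}
Points have zero capacity. So for small $\rho$ there is a function $\varphi$ on $\widetilde\Sigma$ with $Q(\varphi,\varphi)<0$ which vanishes over the discs $D_{6\rho}(p)$, $p\in\mathcal P$. Given $\mathcal S$, we may also make $\varphi$ vanish over a neighborhood of $\mathcal S\cap\Sigma$.

Around each $p\in\mathcal P$ choose a cylinder of radius in $(4\rho,5\rho)$. Around the points of $\mathcal S\cap\Sigma$ outside these cylinders choose much smaller cylinders. We can arrange that all the cylinders are disjoint, that their boundaries avoid $\mathcal S$, and that they avoid the image of $\spt\varphi$. Let $\Sigma^\circ$ be the part of $\widetilde\Sigma$ lying outside them. It is connected.

Any remaining point of $\mathcal S$ is surrounded by a small sphere disjoint from $\spt V_n$ for large $n$. By the maximum principle, $V_n$ vanishes inside that sphere.

Pass to the double cover of $T$ if $\Sigma$ is one-sided. Over $\Sigma^\circ$, the varifold $V_n$ is a sum of $\F'_n$-minimal graphs $u_n^1\le\dots\le u_n^m$ tending smoothly to zero. The difference $u_n^m-u_n^1\ge0$ solves a linear elliptic equation whose coefficients converge to those of the Jacobi equation.

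Suppose that this difference is nonzero for infinitely many $n$. Normalizing at a point and using the Harnack inequality, we obtain a positive Jacobi field on $\Sigma^\circ$. This implies $Q(\varphi,\varphi)\ge0$, a contradiction. So the graphs coincide, and Lemma \ref{lem:cylinder} applies in each cylinder. The last assertion follows from the inverse function theorem.
\end{proof}

\begin{corollary}\label{cor:finite}
\begin{enumerate}[label=\textup{(\alph*)}]
\item In Theorem \ref{thm:White}\textup{(c)}, if $\widetilde\Sigma$ is unstable, then $m=1$ and the convergence is smooth everywhere.
\item If $\widetilde\Sigma$ is nondegenerate for all $\Sigma\in\mathcal M(g,a)$, then $\mathcal M(g,a)$ is finite.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is Lemma \ref{lem:collapse} with $\mathcal P=\emptyset$, together with elliptic regularity.

For (b), let $\Sigma_n\in\mathcal M(g,a)$ converge to $m|\Sigma|$. Then $\widetilde\Sigma_n$ contains a copy of $\widetilde\Sigma$ with finitely many discs removed, so $\Sigma\in\mathcal M(g,a)$. If $\widetilde\Sigma$ is unstable, Lemma \ref{lem:collapse} gives $\Sigma_n=\Sigma$ for large $n$. Otherwise $\widetilde\Sigma$ is strictly stable. The graphs of small multiples of its first eigenfunction then bound strictly mean convex neighborhoods of $\Sigma$. The maximum principle again gives $\Sigma_n=\Sigma$ for large $n$.
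\end{proof}

\subsection{The perturbed energy}\label{sec:energy}
Assume the hypotheses of Theorem \ref{thm:mult}. Let $\mathcal U$ be the set of $\Sigma\in\mathcal M(g,\omega)$ with $\widetilde\Sigma$ unstable. It is finite. Put
\[
L=3^d+n_0.
\]
On each $\Sigma\in\mathcal U$ we mark $L$ points which lie on no other member of $\mathcal U$.

For small $\rho$, the \emph{box} at a marked point $p\in\Sigma$ is $Z_{3\rho}(p)$. Choose smooth functions $\zeta_p^+,\zeta_p^-$ with disjoint compact supports in the interior of the box. We require that they are independent of $t$ for $|t|\le\rho$, and that
\[
0\le\zeta_p^\pm\le C\rho^{-2},\qquad\int\zeta_p^\pm\,d\mu_{|\Sigma|}=1.
\]
Here and below $C$ does not depend on $\rho$ or $\sigma$.

Fix a smooth even function $\chi\ge0$ which equals $s^2$ for $|s|\le1$ and is constant for $|s|\ge2$. Put $\chi_\sigma(s)=\sigma^2\chi(s/\sigma)$. Then
\begin{equation}\label{eq:chi}
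\chi_\sigma(s)\le C\min(s^2,\sigma^2),\qquad|\chi_\sigma'(s)|\le C\min(|s|,\sigma),\qquad|\chi_\sigma''|\le C.
\end{equation}
For a small constant $\kappa>0$, to be fixed in Proposition \ref{prop:rigid}, define
\begin{gather*}
k(y,z)=\kappa\sum_p\zeta_p^+(y)\,\zeta_p^-(z)\,\chi_\sigma\bigl(t(y)-t(z)\bigr),\\
\E(V)=\E_{\rho,\sigma}(V)=\F(V)-\min\Bigl\{1,\iint k\,d\mu_V\,d\mu_V\Bigr\}.
\end{gather*}
The minimum only serves to ensure $\E\ge\F-1$. We always take $\sigma$ small in terms of $\rho$, so the truncation is inactive in the bounded range of masses that occurs. In that range $|\E-\F|\le C_\rho\sigma^2$. In particular the $\E$-width of $\Lambda$ tends to $\omega$ as $\sigma\to0$.

Define the \emph{frozen integrand}
\[
F_V=(1-w_V)F,\qquad w_V(y)=\int\bigl(k(y,z)+k(z,y)\bigr)\,d\mu_V(z).
\]
It is smooth, even and elliptic, and it equals $F$ outside the boxes. For fixed $\rho$ and $\sigma$, it depends continuously on $V$ in the smooth topology. By \eqref{eq:chi}, on the box at $p$,
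\begin{equation}\label{eq:w}
\|w_V\|_{C^1}\le C_\rho\sigma,\qquad|D^2w_V|\le C\kappa\rho^{-2}\int(\zeta_p^++\zeta_p^-)\,d\mu_V+C_\rho\sigma.
\end{equation}
Expanding the double integral gives
\begin{equation}\label{eq:expand}
\E(W)-\E(V)=\F_V(W)-\F_V(V)-\iint k\,d(\mu_W-\mu_V)\,d(\mu_W-\mu_V).
\end{equation}
We use three consequences.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} $V$ is $\E$-stationary in an open set if and only if it is $\F_V$-stationary there.
\item\label{E2} Suppose that $W=V$ outside a set which, for each $p$, meets at most one of $\spt\zeta_p^\pm$. Then the last term of \eqref{eq:expand} vanishes.
\item\label{E3} Call a ball \emph{admissible} if it contains every box it meets. Changes of $\E$ caused by deformations in disjoint admissible balls add up.
\end{enumerate}

\begin{proposition}[Rigidity]\label{prop:rigid}
If $\kappa$ is small enough, depending only on $F$, $\omega$ and $\mathcal U$, the following holds. Let $\Sigma\in\mathcal U$ and $m\F(\Sigma)\le\omega$. Let $T$ be a tube whose closure contains no marked points other than those of $\Sigma$. Fix a sufficiently small $\rho$, and let $\sigma_n\to0$.

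Let $V_n$ have bounded mass and be $\E_{\rho,\sigma_n}$-stationary in $T$. Suppose that $V_n\to m|\Sigma|$ in $T$ as varifolds, and smoothly outside the boxes and a finite set. Then $V_n=m|\Sigma|$ in any smaller tube, for large $n$.
\end{proposition}

\begin{proof}
At each marked point of $\Sigma$ we have $\int\zeta_p^\pm\,d\mu_{V_n}\to m$. Also $m$ is bounded in terms of $\omega$ and $\mathcal U$. For small $\kappa$, \ref{E1} and \eqref{eq:w} allow us to apply Lemma \ref{lem:collapse}. Thus $V_n=m|\graph u_n|$ with $u_n\to0$ in $C^2$.

Write $u=u_n$ and $\sigma=\sigma_n$, and let $\|\cdot\|$ be the $H^1(\Sigma)$ norm. Let $J_u=1+o(1)$ be the energy density of $\graph u$ with respect to $\mu=\mu_{|\Sigma|}$. The interaction term in the tube is
\[
\kappa m^2\sum_p\iint\zeta_p^+(x)\zeta_p^-(x')\,\chi_\sigma\bigl(u(x)-u(x')\bigr)J_u(x)J_u(x')\,d\mu(x)\,d\mu(x').
\]
Vary $u$ in a direction $\varphi$. The variation of $\F$ is
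\[
mQ(u,\varphi)+o(1)\|u\|\|\varphi\|.
\]
In the interaction term, the variation of the factors $J_u$ contributes at most $C_\rho\|u\|_{C^0}\|u\|\|\varphi\|$, because $\chi_\sigma(s)\le Cs^2$. For the variation of $\chi_\sigma$ we use $|\chi_\sigma'(s)|\le C|s|$ and the scale invariant Poincar\'e inequality
\[
\rho^{-4}\iint_{D_{3\rho}\times D_{3\rho}}|u(x)-u(x')|^2\le C\int_{D_{3\rho}}|\nabla u|^2.
\]
The discs are disjoint, so this contribution is at most $C\kappa m^2\|u\|\|\varphi\|$. Stationarity therefore gives
\[
|Q(u,\varphi)|\le\bigl(C\kappa m+o(1)\bigr)\|u\|\|\varphi\|\qquad\text{for all }\varphi.
\]
Since $\Sigma$ is nondegenerate, $\sup_{\|\varphi\|=1}|Q(u,\varphi)|\ge c\|u\|$. If $C\kappa m<c$, then $u=0$ for large $n$.
\end{proof}

From now on $\kappa$ is fixed. It is essential that it does not depend on $\rho$.

\subsection{Pull-tight and almost minimizing sequences}
The next proposition follows the scheme of Almgren and Pitts \cite{P,CD}. We include the proof because $\E$ is not linear. It also applies to $\E=\F$, with no boxes and no nondegeneracy assumption.

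\begin{proposition}\label{prop:minmax}
Let $\omega_\E$ be the $\E$-width of $\Lambda$, and take an $\E$-minimizing sequence. Along a subsequence, some of its slices converge to an $\E$-stationary varifold $V$ with $\E(V)=\omega_\E$.

Moreover, $V$ is the limit of slices $\Sigma_j$ of a minimizing sequence with the following property, for some $\eps_j\to0$. In every separated collection of $L$ admissible balls, there is one in which $\Sigma_j$ is smooth and $\eps_j$-almost minimizing for $\E$.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: pull-tight.}
We work in a compact metric space of varifolds of bounded mass. Fix $j$. By a partition of unity, choose vector fields $X(V)$, continuous in $V$, with $\delta\E(V)(X(V))\le-1$ at distance at least $1/(2j)$ from the stationary varifolds. Let $\beta(V)\in[0,1]$ be a cutoff equal to $0$ within distance $1/(2j)$ of them and to $1$ at distance at least $1/j$.

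For a small $\tau\in(0,1/j)$, flowing along $X(V)$ for time $\tau\beta(V)$ moves $V$ by less than $1/j$. It also lowers $\E$ by at least $\tau\beta(V)/2$. Put $\eps=\eps_j=\tau/8$. Apply this deformation to a member of the sequence with $\max\E<\omega_\E+\eps/4$, and call the result $\{\Sigma_y\}$. For $y$ in
\[
Y=\{y\in X:\E(\Sigma_y)\ge\omega_\E-\eps\},
\]
the slice $\Sigma_y$ is within $2/j$ of a stationary varifold.

\smallskip\noindent\textbf{Step 2: selection.}
Suppose that every $y\in Y$ has a separated collection of $3^d$ admissible balls in none of which $\Sigma_y$ is $\eps$-almost minimizing. For parameters near $y$, the corresponding isotopies lower $\E$ by at least $\eps/2$ and never raise it by more than $2\theta\eps$.

Take a fine cubical grid in $\R^d$. For each closed cube $q$ meeting $Y$, let $q^*$ be the concentric open cube of twice the side. If the grid is fine enough, one such collection of balls and isotopies works on all of $q^*\cap X$.

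Order the cubes by increasing radius of their balls, and choose one ball for each cube in turn. Each $q^*$ meets at most $3^d-1$ others. A ball chosen earlier meets at most one ball of the current collection, because that collection is separated. So we can choose disjoint balls for overlapping cubes.

Run the isotopy of $q$ up to a time which depends continuously on $y$, equals $1$ on $q$, and equals $0$ outside $q^*$. At most $2^d$ isotopies are active at any $y$. By \ref{E3}, the new energy is less than
\[
\omega_\E+\tfrac\eps4-\tfrac\eps2+2^d\cdot2\theta\eps=\omega_\E\quad\text{on }Y,
\]
and less than $\omega_\E-\eps+\eps/4$ outside $Y$. This contradicts the definition of $\omega_\E$.

So some $y\in Y$ has no such collection, and we take $\Sigma_j=\Sigma_y$. Among $L$ disjoint balls, at most $n_0$ contain a singular point of $\Sigma_j$. This gives the stated property.
\end{proof}

\begin{lemma}\label{lem:points}
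Let $P_j$ be properties of balls which pass to smaller balls, and let $K$ be closed. Suppose that for every separated collection of $L$ balls with closures disjoint from $K$, and all large $j$, one of the balls has $P_j$. Then there are a subsequence and a set $\mathcal S$ of fewer than $L$ points such that each point outside $K\cup\mathcal S$ lies in a ball having $P_j$ for all large $j$.
\end{lemma}

\begin{proof}
Take a countable basis of balls. Along a diagonal subsequence, each basis ball either eventually has $P_j$ or eventually fails it. Let $\mathcal S$ consist of the points outside $K$ which lie in no ball of the first kind. If it had $L$ points, small separated balls around them would all eventually fail $P_j$.
\end{proof}

Taking $\E=\F$ and using Corollary \ref{cor:regular}, we obtain the following.

\begin{corollary}\label{cor:exist}
For any integrand and any minimizing sequence in a saturated set of width $\omega>0$, some slices subconverge to a regular varifold of energy $\omega$ satisfying \eqref{eq:genus}.
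\end{corollary}

\subsection{Proof of Theorem \ref{thm:mult}: separating the sheets}

\begin{proof}
\noindent\textbf{Step 1: the candidate.}
Let $V_{\rho,\sigma}$ be given by Proposition \ref{prop:minmax} for $\E_{\rho,\sigma}$. Away from the boxes, changes of $\E$ and $\F$ agree. By Theorem \ref{thm:DHW}(a), $V_{\rho,\sigma}$ therefore has the following property.
\begin{itemize}
\item[$(*)$] It is regular and stable in at least one ball of every separated collection of $L$ balls disjoint from the boxes.
\end{itemize}
For fixed $\rho$, let $V_\rho$ be a subsequential limit as $\sigma\to0$. It has energy $\omega$, and it is $\F$-stationary by \ref{E1} and \eqref{eq:w}. It inherits $(*)$ by Theorem \ref{thm:White}(a). Let $V$ be a subsequential limit of $V_\rho$ as $\rho\to0$. Then $V$ is stationary and $\F(V)=\omega$.

A diagonal choice of the slices in Proposition \ref{prop:minmax} converges to $V$. These slices belong to an $\F$-minimizing sequence. The boxes shrink to the marked points. By Lemma \ref{lem:points}, a subsequence is almost minimizing for $\F$ near each point outside a finite set. So $V$ is regular and satisfies \eqref{eq:genus}, by Corollary \ref{cor:regular}.

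It remains to prove (1). Suppose that a component $\Sigma$ of $V$ has multiplicity $m\ge2$ and that $\widetilde\Sigma$ is unstable. By \eqref{eq:genus}, $\Sigma\in\mathcal U$.

\smallskip\noindent\textbf{Step 2: the perturbed critical points contain $m|\Sigma|$.}
Choose a tube $T$ around $\Sigma$ whose closure avoids the other components of $V$ and the marked points not on $\Sigma$. We will shrink $T$ slightly three times without changing notation. Choose $R$ with $4R\le r_0$ so that, for the $L$ marked points $p\in\Sigma$, the balls $B_{2R}(p)$ are separated and the cylinders $Z_{4R}(p)$ lie well inside $T$.

By $(*)$, Lemma \ref{lem:points} and Theorem \ref{thm:White}(a), $V_\rho\to V$ smoothly outside a finite set, along a subsequence. Lemma \ref{lem:collapse} with $\mathcal P=\emptyset$ gives $V_\rho=m|\Sigma|$ in $T$ for small $\rho$.

At each marked point $p\in\Sigma$, a logarithmic cutoff $v$ equal to $1$ on $D_{3\rho}(p)$ and supported in $D_{R/8}(p)$ satisfies $Q(v,v)\le C_R/|\log\rho|$. We now fix $\rho$ so small that the preceding conclusions hold, Proposition \ref{prop:rigid} applies, and
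\begin{equation}\label{eq:cap}
Q(v,v)<4\kappa.
\end{equation}

By $(*)$ again, $V_{\rho,\sigma}\to V_\rho$ smoothly outside the boxes and a finite set, along a subsequence. Proposition \ref{prop:rigid} gives
\[
V_{\rho,\sigma}=m|\Sigma|\quad\text{in }T
\]
for all small $\sigma$ in that subsequence.

\smallskip\noindent\textbf{Step 3: a replacement.}
Fix such a $\sigma$, and let $\Sigma_j\to V_{\rho,\sigma}$ be the slices of Proposition \ref{prop:minmax}. The balls $B_{2R}(p)$ are admissible. So a subsequence is $\eps_j$-almost minimizing for $\E$ in one of them. We may assume that this $p$ is the same for all $\sigma$. Choose $U=B_{R'}(p)$, with $R/2<R'<R$, whose boundary is transverse to every $\Sigma_j$.

Consider the images of $\Sigma_j$ under isotopies supported in $U$ along which $\E\le\E(\Sigma_j)+\theta\eps_j$. Let $\Sigma_j^l$, $l\in\mathbb N$, be an $\E$-minimizing sequence in this class, with $\E(\Sigma_j^l)\le\E(\Sigma_j)$. Let $W_j$ be a subsequential limit as $l\to\infty$.

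By concatenation, an isotopy in $U$ which never raises $\E(\Sigma_j^l)$ by more than $\theta\eps_j$ lowers it by at most $o(1)$ as $l\to\infty$. In particular, $W_j$ is $\E$-stationary and $\E$-stable in $U$.

Let $O\subset U$ be a ball meeting at most one of $\spt\zeta_p^\pm$. By \ref{E2}, deformations of $\Sigma_j^l$ in $O$ change $\E$ exactly as they change the energy of the integrand frozen at $\Sigma_j^l$. These integrands converge uniformly to $F_{W_j}$. Hence, for large $l$, an isotopy in $O$ which never raises $\F_{W_j}$ by more than $\theta\eps_j/2$ lowers it by at most $o(1)$.

By Theorem \ref{thm:DHW}(a), $W_j$ is regular and stable for $\F_{W_j}$ in every such $O$. So it is smooth in all of $U$. By Theorem \ref{thm:DHW}(c), every component which reaches $\de U$ has multiplicity one.

\smallskip\noindent\textbf{Step 4: the replacements converge to $m|\Sigma|$.}
Let $W^\sigma$ be a subsequential limit of $W_j$. It equals $V_{\rho,\sigma}$ outside $\overline U$. By concatenation, each $\Sigma_j^l$ is still $\eps_j$-almost minimizing for $\E$ in $B_{2R}(p)$. A diagonal sequence of these converges to $W^\sigma$. Therefore $W^\sigma$ is $\E$-stationary in $B_{2R}(p)$, and hence in $T$. It is also regular and stable in every ball of $B_{2R}(p)$ which avoids the box.

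As $\sigma\to0$, any limit of $W^\sigma$ is $\F$-stationary in $T$ and equals $m|\Sigma|$ in $T\setminus\overline B_R(p)$. Lemma \ref{lem:cylinder}, applied in $Z_{4R}(p)$ to a constant sequence, shows that this limit is $m|\Sigma|$ in $T$. By Theorem \ref{thm:White}(a), the convergence is smooth outside the boxes. Proposition \ref{prop:rigid} now gives $W^\sigma=m|\Sigma|$ in $T$ for small $\sigma$. Fix one such $\sigma$.

\smallskip\noindent\textbf{Step 5: lifting one sheet.}
The integrands $F_{W_j}$ converge smoothly, and the balls $O$ of Step 3 do not depend on $j$. By Theorem \ref{thm:White}(a), $W_j\to m|\Sigma|$ smoothly in $U$.

A closed component of $W_j$ in $U$ would lie in $B_{10\rho}(p)$. Indeed, outside that ball the frozen integrand is $F$ and the spheres centered at $p$ are strictly mean convex. So the sheets of $W_j$ over $D_{R/4}(p)$ belong to components which reach $\de U$, and they have multiplicity one. Thus $W_j$ consists there of $m$ disjoint graphs
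\[
u_j^1<\dots<u_j^m,\qquad u_j^a\to0\ \text{smoothly}.
\]

Let $e_j(s)$ be the value of $\E$ after replacing $u_j^m$ by $u_j^m+sv$. The graphs are disjoint, so for small $s$ this is an ambient deformation supported in $U$. Hence $e_j''(0)\ge0$.

The functions $e_j$ converge in $C^2$ near $s=0$ to the corresponding function $e$ for $m$ copies of $\Sigma$. Exactly $2(m-1)$ ordered pairs of sheets have height difference $\pm s$ across the box. All other pairs have height difference zero. By the normalization of $\zeta_p^\pm$,
\[
e(s)=e(0)+\tfrac12Q(v,v)s^2-2\kappa(m-1)s^2+O(s^3).
\]
So $e''(0)=Q(v,v)-4\kappa(m-1)<0$ by \eqref{eq:cap}. This contradiction proves the theorem.
\end{proof}

\section{Four anisotropic minimal spheres}\label{sec:four}

In this section $N$ is diffeomorphic to $S^3$ and $g=0$. Every closed surface is then two-sided, and \eqref{eq:genus} says that all components are spheres.

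\subsection{The case without stable spheres}

\begin{lemma}\label{lem:Frankel}
If no minimal sphere of energy at most $a$ is stable, then any two minimal spheres of energy at most $a$ intersect.
\end{lemma}

\begin{proof}
Suppose that two of them are disjoint. Push each into the region between them using its first eigenfunction. We obtain a domain $M\cong S^2\times[0,1]$ with strictly mean convex boundary, whose boundary components have energy less than $a$.

Minimize $\F$ among spheres in the interior of $M$ which separate the two boundary components. The infimum is positive and less than $a$. The limit $V$ of a minimizing sequence has nonnegative first variation for inward vector fields, so its support avoids $\de M$.

The sequence is almost minimizing near every point. This follows from minimality in the interior of $M$, and from the vanishing of the limit mass elsewhere. By Theorem \ref{thm:DHW}, $V$ is a union of minimal spheres. Each is stable, by minimality. This is a contradiction.
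\end{proof}

\begin{proposition}\label{prop:count}
Let $\mathcal W$ be a $(k+1)$-dimensional space of smooth functions on $N$. Suppose that the zero sets of its nonzero elements form a genus zero family over $\mathbb{RP}^k$, with maximal energy less than $a$. If no minimal sphere of energy at most $a$ is stable, then there are at least $k$ minimal spheres of energy at most $a$.
\end{proposition}

\begin{proof}
For a compact symmetric subset $Y$ of the unit sphere of $\mathcal W$, let $\gamma(Y)$ be its Krasnoselskii genus. This is the least $n$ for which there is a continuous odd map $Y\to\R^n\setminus\{0\}$. It is subadditive, and the whole sphere has genus $k+1$.

For $1\le i\le k$, let $\Lambda_i$ consist of the families
\[
\Sigma_f=\Phi_f(\{f=0\}),\qquad f\in Y/\pm,
\]
with $\gamma(Y)\ge i+1$ and $\Phi:Y/\pm\to\mathrm{Diff}_0(N)$ continuous. These sets are saturated. Their widths satisfy $\omega_1\le\dots\le\omega_k<a$.

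Let $B$ be a ball, and let $\phi\ge0$ be a cutoff equal to $1$ on $B$. The function
\[
f\mapsto\vol\bigl(B\cap\Phi_f\{f>0\}\bigr)-\vol\bigl(B\cap\Phi_f\{f<0\}\bigr)
\]
is odd and continuous. By the relative isoperimetric inequality, it does not vanish when $\Sigma_f$ has small area in $B$. So there is $\eta=\eta(B)>0$ with
\begin{equation}\label{eq:LS}
\gamma\Bigl(\Bigl\{f\in Y:\int_{\Sigma_f}\phi\le\eta\Bigr\}\Bigr)\le1.
\end{equation}
In particular $\omega_1>0$.

\smallskip\noindent\textbf{Step 1: the widths are distinct.}
We may assume that $\mathcal M(0,a)$ is finite. Choose $B$ and $\phi$ so that $\spt\phi$ avoids all its members. Suppose that $\omega_i=\omega_{i+1}$, and take a minimizing sequence in $\Lambda_{i+1}$.

Restrict each family to the set where $\int_{\Sigma_f}\phi\ge\eta$. By \eqref{eq:LS} and subadditivity, this gives a minimizing sequence in $\Lambda_i$. Corollary \ref{cor:exist} produces a union of minimal spheres, of total energy $\omega_i$, which meets $\spt\phi$. This is a contradiction.

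\smallskip\noindent\textbf{Step 2: each width is the energy of one sphere.}
Suppose first that all members of $\mathcal M(0,a)$ are nondegenerate. By Theorem \ref{thm:mult}, $\omega_i$ is attained by disjoint minimal spheres of multiplicity one. By Lemma \ref{lem:Frankel} there is only one.

In general, let $F_n\to F$. By Theorem \ref{thm:White}(c) and Corollary \ref{cor:finite}(a), $\F_n$-minimal spheres of energy at most $a$ subconverge smoothly, with multiplicity one, to members of $\mathcal M(0,a)$. In particular, they are unstable for large $n$, and $\mathcal M(0,a)$ is compact. The widths are continuous in the integrand. So it suffices to find $F_n\to F$ for which these spheres are all nondegenerate.

We use the transversality argument of \cite{W91}. Replacing $F$ by $e^{sh}F$ changes the anisotropic mean curvature of a minimal sphere at rate $\langle D_\nu G,\nabla h\rangle$. This can be any function on the sphere, because $D_\nu G$ is transverse to it. By compactness, there are $h_1,\dots,h_q$ for which these rates span the cokernel of the Jacobi operator at every member of $\mathcal M(0,a)$.

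Near $\{0\}\times\mathcal M(0,a)$, the pairs $(s,\Sigma)$ with $\Sigma$ minimal for $e^{\sum s_lh_l}F$ then form a smooth $q$-manifold. By Sard's theorem, its projection to $s$ has regular values tending to $0$. They give the required integrands.
\end{proof}

\subsection{Capping off a stable sphere}

\begin{proposition}\label{prop:ball}
Let $B\subset N$ be an open ball bounded by a strictly stable minimal sphere $S$. If $B$ contains no stable minimal sphere, then it contains at least two minimal spheres.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: the capped manifolds.}
Foliate a neighborhood of $S$ by the graphs of $t$ times the first eigenfunction, for $|t|<\tau$, with $t<0$ in $B$. Regard $G$ as a function of conormals $\xi$. The vector field $\de_\xi G(\cdot\,;dt)$ is transverse to the leaves. Use its integral curves to define product coordinates $(x,t)$.

Take a background metric on $N$ which in this collar is the product of a round metric with $dt^2$. Express the same energy $\F$ in this metric, and write $\xi=(\xi',\xi_t)$. By construction, $\de_{\xi'}G(x,t;dt)=0$. The first variation density of a leaf in the direction $\de_t$ is therefore $\de_tG(x,t;dt)$. Strict stability gives
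\[
-C|t|\le\de_tG(x,t;dt)<0\qquad\text{for }-\tau<t<0.
\]
For unit $\xi$, evenness and ellipticity now imply
\begin{equation}\label{eq:tilt}
c|\xi'|^2\le G-\xi_t\,\de_{\xi_t}G\le C|\xi'|^2,\qquad|\de_tG|\le C(|t|+|\xi'|^2).
\end{equation}

Choose smooth functions $\vartheta_n:(-\tau,\infty)\to(-\tau,0)$ with $0<\vartheta_n'\le1$ and $\vartheta_n(t)=t$ for $t\le-1/n$. We also require $\vartheta_n'\to0$ locally uniformly on $\{t>0\}$. Attach a product cylinder to $B$, and define
\[
G_n(x,t;\xi)=G(x,\vartheta_n(t);\xi)\qquad\text{for }-\tau<t\le n.
\]
For $t\ge n$ continue by
\[
G_n=e^{-b(t-n)}\Bigl[\bigl(1-\beta(t-n)\bigr)G(x,\vartheta_n(t);\xi)+\beta(t-n)|\xi|\Bigr].
\]
Here $\beta$ rises from $0$ to $1$ on $[1,2]$. The smooth function $b$ vanishes on $(-\infty,0]$, has $b'>0$ on $(0,\infty)$, and has large derivative on $[1,2]$. Then $\de_tG_n(x,t;dt)<0$ throughout.

For $t\ge n+2$ the energy is the area of a rotationally symmetric metric with shrinking leaves. Close it off with a fixed rotationally symmetric cap with shrinking leaves. We obtain integrands $F_n$ on $3$-spheres $N_n$, equal to $F$ on $B\setminus\{t\ge-1/n\}$. The leaves $\{t=\mathrm{const}\}$, $t>-\tau$, bound strictly mean convex balls which shrink to the tip of the cap. The constants in \eqref{eq:A} are uniform in $n$.

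\smallskip\noindent\textbf{Step 2: two-parameter families of bounded energy.}
Extend the foliation over $B$ by concentric spheres. Identify $N_n$ with $S^3\subset\R^4$ so that the leaves are the level sets of $x_4$ and the $t$-lines lie on meridians. The energy densities of the leaves, relative to the unit sphere of meridians, are bounded by a constant $C_0$ independent of $n$. Let
\[
\mathcal W=\operatorname{span}\{1,\ x_4,\ x_4^2+\delta x_1\},\qquad\delta>0.
\]
A zero set is empty, a pole, a leaf, or a set $\{\delta x_1=P(x_4)\}$ with $-P$ monic and quadratic. In the last case it is obtained by rotating arcs of a graph in the disc $\{x_1^2+x_4^2\le1\}$. So it has genus zero and at most four singular points.

The zero sets vary smoothly away from their singular points. They have uniformly small area in small balls, since their degree is bounded. Hence they form a family in our sense.

Each zero set meets a meridian at most four times. In the quadratic case it meets each leaf in at most one circle, and only when $|P(x_4)|\le\delta$. The measure of this set of latitudes tends to zero with $\delta$, uniformly in $P$. Use $G_n(\xi)\le G_n(0,\xi_t)+G_n(\xi',0)$, with the area formula for the first term and the coarea formula for the second. For $\delta=\delta_n$ small, all energies are less than
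\[
a:=16\pi C_0+1.
\]

\smallskip\noindent\textbf{Step 3: for large $n$, no $\F_n$-minimal sphere of energy at most $a$ meets $\{t\ge-1/n\}$.}
Suppose that such spheres $M_n$ exist along a subsequence. By the maximum principle, $M_n$ is not contained in the ball $\{t>-\tau/2\}$. Being connected, it meets every leaf with $-\tau/2\le t\le-1/n$. By \eqref{eq:A} and Gauss--Bonnet, $\int_{M_n}|A|^2\le C$.

Let $V$ be a varifold limit of $M_n$ in the open ball $B$. In $B$ it is $\F$-stationary and integral, and its ordinary mean curvature is in $L^2$. Simon's lower density estimate \cite{Si} shows that all but finitely many limit points of the $M_n$ in $B$ lie in $\spt V$. So $\spt V$ accumulates at $S$. We regard $V$ as a varifold in $N$, with $\|V\|(S)=0$.

Stationarity of $M_n$ under $\phi(t)\de_t$ reads
\[
\int_{M_n}\phi'\,(G_n-\xi_t\,\de_{\xi_t}G_n)+\phi\,\de_tG_n=0.
\]
Let $\phi$ vanish for $t\le-\eps$, have slope $1$ on $[-\eps,\eps]$, and decrease linearly to zero on $[\eps,\eps+\ell]$. By \eqref{eq:tilt} and the choice of $\vartheta_n$,
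\[
c\int_{M_n\cap\{|t|<\eps\}}|\xi'|^2\le C\eps\int_{M_n\cap\{|t|<\eps\}}\bigl(|\vartheta_n|+|\xi'|^2\bigr)+\frac C\ell+o(1).
\]
For small $\eps$ we absorb the term $|\xi'|^2$. Letting $n\to\infty$ and then $\ell\to\infty$, we obtain
\[
\int_{\{-\eps<t<0\}}|\xi'|^2\,dV\le C\eps^2m(\eps),\qquad m(\eps):=\|V\|(\{-\eps\le t<0\}).
\]
Note that $m(\eps)\to0$ as $\eps\to0$.

Now cut off an arbitrary smooth vector field on $N$ by a function of $t$ which falls from $1$ to $0$ on $[-\eps,-\eps/2]$. The resulting error in the first variation, of either $\F$ or the area, vanishes on planes with $\xi'=0$. It is therefore at most
\[
\frac C\eps\int_{\{-\eps<t<0\}}|\xi'|\,dV\le Cm(\eps).
\]
So $V$ is $\F$-stationary in all of $N$, and it has $L^2$ mean curvature in all of $N$.

The support of $V$ lies in $\overline B$ and meets $S$. By the strong maximum principle it contains $S$. But an integral $2$-varifold with $L^2$ mean curvature has density at least one at every point of its support; see \cite{Si} and \cite[Appendix A]{KS}. This contradicts $\|V\|(S)=0$.

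\smallskip\noindent\textbf{Step 4: conclusion.}
For large $n$, all $\F_n$-minimal spheres of energy at most $a$ are $\F$-minimal spheres in $B$. So none of them is stable. Proposition \ref{prop:count} with $k=2$ gives two of them.
\end{proof}

\subsection{Proof of Theorem \ref{thm:four}}

\begin{proof}
If there is no stable minimal sphere, identify $N$ with $S^3\subset\R^4$. Apply Proposition \ref{prop:count} to the five-dimensional space of affine functions, with $a$ large. This gives four spheres.

Now let $S$ be a stable minimal sphere. We may assume that there are only finitely many minimal spheres. On each side of $S$, choose an innermost open ball bounded by a stable minimal sphere, possibly $S$ itself. By hypothesis, the boundaries of these balls are strictly stable. The two balls are disjoint from each other and from $S$. Each contains two minimal spheres by Proposition \ref{prop:ball}. Together with $S$, this gives five.
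\end{proof}

\end{document}
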